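\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\J}{\mathcal J}
\newcommand{\HH}{\mathcal H}
\newcommand{\Lb}{\underline L}
\newcommand{\bh}{\mathbf h}
\newcommand{\bg}{\mathbf g}
\newcommand{\bD}{\mathbf D}
\newcommand{\bp}{\mathbf p}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Quasilinear waves and a positive Kirchhoff formula]
{Sharp local well-posedness of quasilinear wave equations by a positive Kirchhoff formula}
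\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quasilinear wave equations in $\R^{1+3}$ are locally well-posed in $H^s$ for $s>2$.
Smith and Tataru proved this with a wave packet parametrix, and Wang gave a second proof
by vector fields. Both proofs propagate Sobolev regularity along null hypersurfaces.
We give a short proof which does not. It rests on a linear theorem: the $L^2L^\infty$
Strichartz estimate holds with logarithmic loss as soon as $\p g\in L^2L^\infty$ and
$\Box_g g\in L^1L^\infty$. The main observation is that Kirchhoff's formula can be
arranged so that its error is dominated by its positive main term. The only curvature
quantity of the light cones that enters the formula is then the expansion, which is
needed in $L^\infty$ and without derivatives.
\end{abstract}
\maketitle

\section{\bf Introduction}

This paper concerns the Cauchy problem in $\R^{1+3}$\footnote{Latin indices run from $1$ to $3$,
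Greek indices from $0$ to $3$, and repeated indices are summed. We write $\nabla$ for the
Euclidean spatial gradient, $\p=(\p_t,\nabla)$, and $L^qL^p$ for $L^q_tL^p_x$.}
\begin{equation}\label{wave}
\left\{\begin{aligned}
&-\p_t^2\phi+g^{ij}(\phi)\p_i\p_j\phi=\N^{\alpha\beta}(\phi)\p_\alpha\phi\,\p_\beta\phi,\\
&\ \phi[0]=(\phi_0,\phi_1).
\end{aligned}\right.
\end{equation}
The functions $g^{ij}$ and $\N^{\alpha\beta}$ are smooth, and $(g^{ij})$ is symmetric and
positive definite, with inverse $(g_{ij})$. We use the notation
\[
\phi[t]=(\phi(t),\p_t\phi(t)),\qquad
\|\phi[t]\|_\sigma=\|\phi(t)\|_{H^\sigma}+\|\p_t\phi(t)\|_{H^{\sigma-1}} .
\]
Our aim is a short and complete proof of the following theorem of Smith and Tataru \cite{ST},
stated here as in Wang \cite[Theorem 1.1]{W}.

\begin{theorem}[Main Theorem]\label{main}
Let $s>2$ and $M_0>0$. There are $T_*,M_1>0$ with the following property. If
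$\|\phi_0\|_{H^s}+\|\phi_1\|_{H^{s-1}}\le M_0$, then \eqref{wave} has exactly one solution
$\phi\in C(I_*;H^s)\cap C^1(I_*;H^{s-1})$ on $I_*=[-T_*,T_*]$, and
\begin{equation}\label{mainbound}
\|\p\phi\|_{L^2(I_*;L^\infty)}+\|\p\phi\|_{L^\infty(I_*;H^{s-1})}\le M_1 .
\end{equation}
\end{theorem}

The uniqueness statement does not presuppose \eqref{mainbound}.

\subsection{Earlier work}
Energy estimates and Sobolev embedding treat $s>\frac52$, see Hughes--Kato--Marsden \cite{HKM}.
To go lower one needs Strichartz estimates for the rough metric $g(\phi)$. Bahouri--Chemin
\cite{BC} and Tataru \cite{T1} reached $s>2+\frac14$, and Tataru \cite{T3} reached $s>2+\frac16$.
Klainerman--Rodnianski \cite{KR1} combined the vector field method of \cite{K} with the fact
that $g(\phi)$ itself satisfies a wave equation, and obtained $s>2+\frac{2-\sqrt3}{2}$. For the
Einstein vacuum equations they obtained $s>2$ in \cite{KR2,KR3}. By Lindblad's examples \cite{L},
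the range $s>2$ cannot be enlarged in general.

We know of two proofs of Theorem \ref{main}. Smith and Tataru \cite{ST} establish Sobolev
regularity of a family of null hypersurfaces by characteristic energy estimates. They then build
wave packets on these hypersurfaces, prove that the packets and their errors are almost
orthogonal, and count their overlaps. Wang \cite{W} derives decay from a conformal energy. This
requires angular derivatives of the null expansion, the torsion, the mass aspect function, and a
conformal change of the metric. Later results such as \cite{AIT} and \cite{DLMS} build on one or
the other of these proofs. None of the constructions just listed is used below. On the other hand,
our argument is specific to three space dimensions, whereas \cite{ST} covers dimensions two to five.

\subsection{The bootstrap assumption and the linear estimate}
For a smooth solution on $[0,T]$, $T\le1$, we assume only that
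\begin{equation}\label{BA}
\|\p\phi\|_{L^2([0,T];L^\infty)}\le1. \tag{\bf BA}
\end{equation}
We improve this bound by means of a linear theorem. For a time dependent Riemannian metric
$g=(g_{ij})$ on $\R^3$ and a compact interval $I$, set
\[
\Box_g=\p_t^2-g^{ij}\p_i\p_j,\qquad
\|\psi\|_{X_g}=\|\p\psi\|_{L^\infty(I;L^2)}+\|\Box_g\psi\|_{L^1(I;L^2)},
\]
and let $\HH(I)=\bigcap_{j=0}^2C^j(I;H^{2-j})$. The operator $\Box_g$ acts on matrices entry by entry.

\begin{definition}
Let $|I|\le1$. A metric $g$ on $I\times\R^3$ is \emph{admissible with constant $C_0$} if it is
smooth with bounded derivatives of all orders, its eigenvalues lie in $[C_0^{-1},C_0]$, and
\[
A_I(g):=\int_I\big(\|\p g(t)\|_{L^\infty}^2+\|\Box_gg(t)\|_{L^\infty}\big)\,dt\le C_0 .
\]
\end{definition}

Let $P_\la$, $\la=1,2,4,\dots$, be the Littlewood--Paley projections in $x$.

\begin{theorem}[Strichartz estimate]\label{str}
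Let $g$ be admissible with constant $C_0$. For all $\psi\in\HH(I)$ and all dyadic $\la$,
\[
\|P_\la\p\psi\|_{L^2(I;L^\infty)}\le C\la(\log2\la)^{7/2}\|\psi\|_{X_g},
\]
where $C$ depends only on $C_0$.
\end{theorem}

No Sobolev norm of $g$ appears in this statement, which to our knowledge is new.

\subsection{Scheme of the proof}
Theorem \ref{str} is proved in three steps.

\subsubsection*{$\bullet$ Reduction to short intervals}
We mollify $g$ at frequency $\la$ and divide $I$ into $O((\log\la)^6)$ intervals. On each of them
$A_I$ is so small that it absorbs the logarithms lost later.

\subsubsection*{$\bullet$ Reduction to a Kirchhoff inequality}
Let $\K G(\bp)$ be the integral of $G/(4\pi r)$ over the past light cone of $\bp$, where $r$ is the
time separation from $\bp$. For $\psi$ with zero Cauchy data we show that
\begin{equation}\label{introK}
|\psi-\K\Box\psi|\les\K(b\,|\p\psi|),\qquad \|b\|_{L^1_t}\ll1 .
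\end{equation}
Let $K$ be the norm of a mollified version of $\K$ from $L^1L^2$ to $L^2L^\infty$. We use
\eqref{introK} twice. First, in a $TT^*$ argument, it bounds the Strichartz constant by a logarithm
plus a small multiple of $K$. Second, since $\K$ is positive, it bounds $K$ in terms of the
Strichartz constant plus a small multiple of $K$. Together the two inequalities bound both
quantities. We never estimate how two light cones intersect.

\subsubsection*{$\bullet$ Control of the light cones}
The inequality \eqref{introK} follows from $|\tr\chi+2/r|\les b(t)$, where $\chi$ is the null
second fundamental form of the cone. We first bound $\chi$ on null hypersurfaces issuing from
planes, and pass to cones by a linear ordinary differential equation.

\subsection{The role of positivity, and sources of the method}
Kirchhoff formulas on curved backgrounds go back to Sobolev \cite{So} and Choquet-Bruhat \cite{CB}.
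The version closest to ours is that of Klainerman--Rodnianski \cite{KR4}. In these works the
amplitude solves a transport equation along the cone, and the error contains its angular
derivatives. We take the amplitude $1/r$, which is constant on each section of the cone. The
angular Laplacian then integrates to zero exactly. The price is the error
$(\tr\chi+2/r)\Lb\psi$, which contains a derivative $\Lb$ transversal to the cone and is not
controlled by the energy flux. We estimate it as a source term in $L^1L^2$. Positivity of $\K$ makes
this possible although the coefficient depends on the vertex. This choice of amplitude and the
two-way use of \eqref{introK} are the new ideas of the paper.

The remaining ingredients are borrowed. Positivity of the flat fundamental solution in $\R^{1+3}$
is a classical tool, see John \cite{J}. Frequency truncation of the metric and subdivision of time
come from \cite{BC,T1,T3}, and $TT^*$ through a bilinear energy identity comes from \cite{K,KR1}.
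The structure $\Ric(L,L)=L(V_L)+O(|\p g|^2+|\Box_gg|)$, and its use in the Raychaudhuri equation, are
from \cite{KR1} and are basic to both \cite{ST} and \cite{W}. Recovering $\chi$ from its trace by
an elliptic estimate goes back to \cite{CK}. A logarithmic estimate of the type of \cite{BKM} is
used for this purpose in \cite{KR3}. We need it only with a crude polynomial bound inside the
logarithm. Null graphs issuing from planes, and their use in studying cones, are from \cite{ST}.
The frequency decomposition in the uniqueness proof is of the kind used in \cite{P}.

\smallskip
Section \ref{s2} contains the energy estimates. Section \ref{s3} deduces Theorem \ref{main} from
Theorem \ref{str}, and reduces the latter to short intervals. Section \ref{s4} reduces the short
time estimate to the Kirchhoff inequality. Section \ref{s5} controls the light cones, and
Section \ref{s6} proves the Kirchhoff inequality. An elementary elliptic lemma is proved in the Appendix.

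\section{\bf Energy estimates and the metric}\label{s2}

Constants in $\les$ and $O(\cdot)$ depend only on $C_0$ in statements about admissible metrics.
In statements about \eqref{wave} they depend on $s$, $M_0$ and the coefficients.

Fix a smooth radial function $\varpi$ with $0\le\varpi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$
for $|\xi|\ge2$. Let $P_{\le\la}$ have symbol $\varpi(\xi/\la)$, and set $P_1=P_{\le1}$ and
$P_\la=P_{\le\la}-P_{\le\la/2}$ for $\la\ge2$. The symbol of
$\tilde P_\la=\sum_{\la/4\le\mu\le4\la}P_\mu$ equals $1$ for $\la/4\le|\xi|\le4\la$, and
$P_\la\tilde P_\la=P_\la$.

An \emph{operator of scale $\la$} is convolution in $x$ with $k_\la=\la^3k(\la\,\cdot)$, where $k$
is a fixed Schwartz function. Let $Q_\la$ be convolution with $\la^3(1+\la|x|)^{-4}$. It is bounded
on every $L^p$, and from $L^2$ to $L^\infty$ with norm $O(\la^{3/2})$.

\begin{lemma}\label{comm}
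If $P$ has scale $\la$ and $c$ is Lipschitz, then pointwise
\[
|Pu|+\la^{-1}|\nabla Pu|\les Q_\la|u|,\qquad
|[P,c]\p_ju|\les\|\nabla c\|_{L^\infty}\,Q_\la|u| .
\]
\end{lemma}

\begin{proof}
The first bound is clear. For the second, integrate by parts:
\[
[P,c]\p_ju(x)=\int\big\{(\p_jk_\la)(x-y)(c(y)-c(x))-k_\la(x-y)\p_jc(y)\big\}u(y)\,dy.\qedhere
\]
\end{proof}

\begin{lemma}\label{lin}
Let $g$ be admissible on $I=[t_1,t_2]$ and let $\psi,w\in\HH(I)$. Then
\begin{align}
\|\p\psi\|_{L^\infty L^2}^2&\les\|\p\psi(t_1)\|_{L^2}^2
+\sup_{t\in I}\Big|\int_{t_1}^t\!\int\p_t\psi\,\Box_g\psi\Big|,\label{en0}\\
\|\psi\|_{X_g}&\les\|\p\psi(t_1)\|_{L^2}+\|\Box_g\psi\|_{L^1L^2},\label{en1}\\
\Big|\int_I\!\int\p_\alpha\psi\,\Box_gw\Big|&\les\|\psi\|_{X_g}\|\p w\|_{L^\infty L^2},
\qquad0\le\alpha\le3.\label{en2}
\end{align}
\end{lemma}

\begin{proof}
Let $\bg=-dt^2+g$, so that $\Box_g=-\bg^{\beta\gamma}\p_\beta\p_\gamma$. The Leibniz rule gives
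\begin{align*}
\p_\alpha\psi\,\Box_gw+\p_\alpha w\,\Box_g\psi
={}&\p_\alpha(\bg^{\beta\gamma}\p_\beta\psi\,\p_\gamma w)
-\p_\beta\big(\bg^{\beta\gamma}(\p_\alpha\psi\,\p_\gamma w+\p_\alpha w\,\p_\gamma\psi)\big)\\
&+O(|\p g||\p\psi||\p w|).
\end{align*}
Integration over $I\times\R^3$ yields \eqref{en2}. If $\alpha=0$ and $w=\psi$, the quantity
differentiated in time is $(\p_t\psi)^2+g^{ij}\p_i\psi\p_j\psi$. Gronwall's inequality then gives
\eqref{en0}, and \eqref{en1} follows.
\end{proof}

By a \emph{smooth solution} we mean one that is $C^\infty$ in time with values in every $H^k$.
We quote the following classical facts. Data lying in every $H^k$ give a smooth solution of
\eqref{wave}, which continues for as long as $\|\phi[t]\|_3$ stays bounded \cite{HKM}. Linear wave
equations with admissible metric and smooth data and source have smooth solutions on all of $I$.
Finally, for $\sigma>0$ and smooth $F$ we have \cite[Chapter 2]{BCD}
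\begin{equation}\label{moser}
\begin{gathered}
\|uv\|_{H^\sigma}\les\|u\|_{L^\infty}\|v\|_{H^\sigma}+\|v\|_{L^\infty}\|u\|_{H^\sigma},\\
\|F(u)-F(0)\|_{H^\sigma}\le C(F,\sigma,\|u\|_{L^\infty})\|u\|_{H^\sigma}.
\end{gathered}
\end{equation}

\begin{proposition}[Energy estimates]\label{energy}
Let $\phi$ be a smooth solution of \eqref{wave} on $[0,T]$, $T\le1$, satisfying
$\|\phi[0]\|_s\le M_0$ and \eqref{BA}. Then $g=g(\phi)$ is admissible with a constant $C_0\les1$,
and for every $\sigma\ge2$
\begin{equation}\label{en}
\sup_{0\le t\le T}\|\phi[t]\|_\sigma
+\Big(\sum_\la\la^{2(\sigma-1)}\|P_\la\phi\|_{X_g}^2\Big)^{1/2}\les_\sigma\|\phi[0]\|_\sigma .
\end{equation}
\end{proposition}

\begin{proof}
We have $|\phi|\le\|\phi_0\|_{L^\infty}+1\les1$. By the chain rule and \eqref{wave},
$|\p g|^2+|\Box_gg|\les|\p\phi|^2$. Hence $g$ is admissible.

Write $\Box_gP_\la\phi=P_\la\Box_g\phi+[P_\la,g^{ij}]\p_i\p_j\phi$. We claim that at each time
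\begin{equation}\label{rem}
\Big(\sum_\la\la^{2(\sigma-1)}\|\Box_gP_\la\phi\|_{L^2}^2\Big)^{1/2}
\les_\sigma(1+\|\p\phi\|_{L^\infty}^2)\|\phi[t]\|_\sigma .
\end{equation}
For the term $P_\la\Box_g\phi$ this follows from \eqref{wave} and \eqref{moser}. Consider the
commutator, with $c=g^{ij}(\phi)$ and $u=\p_j\phi$. For $\la\le4$ apply Lemma \ref{comm}. For
$\la\ge8$ split $c=c'+c''$ with $c'=P_{\le\la/8}c$. Then
\begin{align*}
[P_\la,c']\p_iu&=[P_\la,c']\p_i\tilde P_\la u,\\
[P_\la,c'']\p_iu&=\p_iP_\la(c''u)-P_\la(u\,\p_ic'')-c''\p_iP_\la u .
\end{align*}
Therefore
\[
\|[P_\la,c]\p_iu\|_{L^2}\les\|\nabla\phi\|_{L^\infty}
\Big(\|\tilde P_\la u\|_{L^2}+\sum_{\mu\ge\la/4}\mu\|P_\mu c\|_{L^2}\Big).
\]
Multiply by $\la^{\sigma-1}$ and take the $\ell^2$ norm. Since $\sigma>1$, Young's inequality for
sequences and \eqref{moser} give \eqref{rem}.

Now apply \eqref{en1} to each $P_\la\phi$ on $[0,t]$ and sum by Minkowski's inequality. Control
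$\|\phi\|_{L^2}$ by integrating $\p_t\phi$. The left side of \eqref{en}, taken over $[0,t]$, is then
\[
\les_\sigma\|\phi[0]\|_\sigma+\int_0^t(1+\|\p\phi(t')\|_{L^\infty}^2)\|\phi[t']\|_\sigma\,dt' .
\]
Gronwall's inequality and \eqref{BA} finish the proof.
\end{proof}

\section{\bf Reduction to Strichartz estimates on short intervals}\label{s3}

\subsection{The main theorem from the linear estimate}
In this subsection we assume Theorem \ref{str}.

\begin{proposition}[Main estimate]\label{boot}
There is $T_*\in(0,1]$ such that all data in $\bigcap_kH^k$ with $\|\phi[0]\|_s\le M_0$ give a
smooth solution on $[0,T_*]$ satisfying \eqref{BA}.
\end{proposition}

\begin{proof}
Suppose that \eqref{BA} holds on $[0,T]$. Theorem \ref{str} applied to $\tilde P_\la\phi$,
together with \eqref{en}, gives
\[
\|P_\la\p\phi\|_{L^2L^\infty}\les\la^{2-s}(\log2\la)^{7/2}.
\]
Bernstein's inequality gives $\|P_{\le\mu}\p\phi\|_{L^\infty}\les\mu^{1/2}\|\p\phi\|_{H^1}$. Thus,
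for every dyadic $\mu$,
\[
\|\p\phi\|_{L^2([0,T];L^\infty)}\les T^{1/2}\mu^{1/2}+\mu^{-(s-2)/2}.
\]
Choose $\mu$ large and then $T_*$ small, so that the left side is at most $\frac12$ when $T\le T_*$.
By \eqref{en} with $\sigma=3$, the solution continues for as long as \eqref{BA} holds. The
proposition follows by continuity in $T$.
\end{proof}

\begin{lemma}[Differences]\label{diff}
Let $\phi$ be as in Proposition \ref{energy}. Let
$\tilde\phi\in C([0,T];H^s)\cap C^1([0,T];H^{s-1})$ be any solution of the equation in
\eqref{wave}, with $\sup_t\|\tilde\phi[t]\|_s\le M$. Then $w=\tilde\phi-\phi$ satisfies
$\sup_t\|w[t]\|_1\les_M\|w[0]\|_1$.
\end{lemma}

\begin{proof}
Constants may depend on $M$. Let $g=g(\phi)$. Subtracting the equations shows that
$w\in\HH([0,T])$ and
\begin{equation}\label{boxw}
|\Box_gw|\les|w|\big(|\nabla^2\tilde\phi|+|\p\tilde\phi|^2\big)+|\p\phi||\p w|+|\p w|^2 .
\end{equation}
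We take all norms over a subinterval $I'=[t_1,t_2]$, and set
$D=\|w\|_{L^\infty L^2}+\|w\|_{X_g}<\infty$. By Theorem \ref{str}, for every $\delta>0$,
\[
\|P_{\le\la}\p w\|_{L^2L^\infty}\les_\delta\la^{1+\delta}D,\qquad
\|P_\la w\|_{L^2L^\infty}\les_\delta\la^\delta D .
\]
Since also $\|P_\la w\|_{L^2L^2}\les\la^{-1}D$, interpolation and summation give
$\|w\|_{L^2L^p}\les_pD$ for $2\le p<\infty$.

As $s>2$, the function $|\nabla^2\tilde\phi|+|\p\tilde\phi|^2$ is bounded in $L^\infty L^q$ for some
$q\in(2,3]$. So the first term in \eqref{boxw} is $O(D)$ in $L^2L^2$. The same holds for the second
term by \eqref{BA}. For the third, put $u=\p_\alpha w$ and write
$u^2=\sum_\la P_\la u\,(P_{\le\la}u+P_{\le\la/2}u)$, with $P_{\le1/2}=0$. Taking $\delta<s-2$, we get
\[
\|u^2\|_{L^2L^2}\les\sum_\la\la^{1-s}\|u\|_{L^\infty H^{s-1}}\,\la^{1+\delta}D\les D .
\]
Now \eqref{en1} yields $D\les\|w[t_1]\|_1+|I'|^{1/2}D$. If $|I'|$ is a small constant, the last term
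can be absorbed. Iterating over a bounded number of subintervals proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{str}]
Reversing time preserves the form of \eqref{wave}, so we work on $[0,T_*]$. Let $\phi^n$ be the
solutions given by Proposition \ref{boot} for the data $P_{\le2^n}(\phi_0,\phi_1)$. By \eqref{en}
they are bounded in $\|\cdot\|_s$, and by Lemma \ref{diff} they are Cauchy in $\|\cdot\|_1$, both
uniformly in time. By interpolation they converge in $C(H^2)\cap C^1(H^1)$. The limit $\phi$ therefore
solves \eqref{wave}. By Fatou's lemma it satisfies \eqref{BA} and
\[
\sum_\la\la^{2(s-1)}\|P_\la\p\phi\|_{L^\infty L^2}^2\les1 .
\]
Hence $\sum_\la P_\la\p\phi$ converges in $C(H^{s-1})$. This proves that
$\phi\in C(H^s)\cap C^1(H^{s-1})$ and that \eqref{mainbound} holds.

If $\tilde\phi$ is another solution in this class with the same data, Lemma \ref{diff} applied to
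$\phi^n$ and $\tilde\phi$ shows that $\phi^n\to\tilde\phi$. Thus $\tilde\phi=\phi$.
\end{proof}

\subsection{Truncation of the metric}
From now on $\la$ is a dyadic number which is large in terms of $C_0$, and
\[
\ell=\log\la,\qquad\ep=\ell^{-3},\qquad Q=Q_\la .
\]
Fix a Schwartz function $\varphi\ge0$ of integral $1$ whose Fourier transform is supported in the
unit ball. Let $\Phi$ be the corresponding operator of scale $\la$.

\begin{theorem}[Short time estimate]\label{short}
Let $h$ be admissible on $I=[0,T]$ with constant $C_0$, and suppose that
\begin{equation}\label{small}
A_I(h)\le\ep^2,\qquad|\nabla^kh|\le C_0\la^k\quad(k=1,2,3).
\end{equation}
If $\la\ge\la_0(C_0)$, then
$\|P_\la\p\psi\|_{L^2L^\infty}\les\la\ell^{1/2}\|\psi\|_{X_h}$ for all $\psi\in\HH(I)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{str} assuming Theorem \ref{short}]
For bounded $\la$ use Bernstein's inequality. Otherwise set $h_{ij}=\Phi g_{ij}$. Since $\Phi$ is an
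average, the eigenvalues of $h$ lie in $[C_0^{-1},C_0]$. Moreover
\[
|\p h|\le\|\p g\|_{L^\infty},\qquad|\nabla^kh|\les\la^k,\qquad
|g^{ij}-h^{ij}|\les\la^{-1}\|\nabla g\|_{L^\infty}.
\]
For any $P$ of scale $\la$ we have
\[
\Box_hPu=P\Box_gu+[P,g^{ij}]\p_i\p_ju+(g^{ij}-h^{ij})\p_i\p_jPu .
\]
Hence, by Lemma \ref{comm},
\[
|\Box_hPu|\les Q|\Box_gu|+\|\nabla g\|_{L^\infty}\,Q|\nabla u| .
\]
Taking $P=\Phi$ and $u=g_{kl}$ gives $A_I(h)\les1$. Taking $P=\tilde P_\la$ and $u=\psi$ gives
$\|\tilde P_\la\psi\|_{X_h}\les\|\psi\|_{X_g}$. Divide $I$ into $O(\ell^6)$ intervals $I'$ with
$A_{I'}(h)\le\ep^2$. Apply Theorem \ref{short} to $\tilde P_\la\psi$ on each of them, with $C_0$
enlarged by a constant factor, and add the squares. The resulting constant is $O(\la\ell^{3+1/2})$.
\end{proof}

For the rest of the paper $h$ is as in Theorem \ref{short}, and $\Box=\Box_h$.

\section{\bf Reduction to a Kirchhoff inequality}\label{s4}

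The next theorem contains everything we need from the geometry. It is proved in Sections \ref{s5}
and \ref{s6}.

\begin{theorem}[Kirchhoff inequality]\label{kir}
There are a bounded function $b(t)\ge0$ with $\|b\|_{L^1(I)}\les\ell\ep$, and a linear integral
operator $\K$ on $I\times\R^3$, with the following properties.
\begin{enumerate}
\item[(i)] If $G\ge0$ then $\K G\ge0$. Moreover $|\K G|\les\int_I\sup_x|G(t,x)|\,dt$.
\item[(ii)] For every $\mu\ge1$,
\[
|\K Q_\mu f(\tau,x)|\les\int_0^\tau\min\Big(\mu^3(\tau-t),\frac{\mu}{\tau-t}\Big)\|f(t)\|_{L^1}\,dt .
\]
\item[(iii)] If $\psi$ is smooth with bounded derivatives and $\psi[0]=0$, then
$|\psi-\K\Box\psi|\les\K(b\,|\p\psi|)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{short} assuming Theorem \ref{kir}]
Let $K$ be the smallest constant such that
\[
\|\K QG\|_{L^2L^\infty}\le K\|G\|_{L^1L^2}\quad\text{for all }G .
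\]
By (i), $K\les\la^{3/2}$, so $K$ is finite.

Let $\psi$ be smooth with $\psi[0]=0$, and let $P$ have scale $\la$. By Lemma \ref{comm},
$|\p P\psi|\les Q|\p\psi|$ and $|\Box P\psi-P\Box\psi|\les\|\nabla h\|_{L^\infty}Q|\p\psi|$. Apply
(iii) to $P\psi$ and use the positivity of $\K$. This gives
\[
|P\psi-\K P\Box\psi|\les\K Q\big((b+\|\nabla h\|_{L^\infty})|\p\psi|\big),
\]
and consequently
\begin{equation}\label{key}
\|P\psi-\K P\Box\psi\|_{L^2L^\infty}\les\ell\ep K\,\|\p\psi\|_{L^\infty L^2}.
\end{equation}

\smallskip
\emph{Step 1: the Strichartz constant in terms of $K$.} We claim that for dyadic $2\le\mu\le\la$
and all $\psi\in\HH(I)$,
\begin{equation}\label{step1}
\|P_\mu\p\psi\|_{L^2L^\infty}\les\mu(\ell^{1/2}+\ell\ep K)\|\psi\|_{X_h}.
\end{equation}
Take $f\in C_c^\infty((0,T)\times\R^3)$ with $\|f\|_{L^2L^1}\le1$. Solve $\Box w=P_\mu f$,
$w[0]=0$, and put $E=\|\p w\|_{L^\infty L^2}$. By \eqref{en2},
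\[
\Big|\int_I\!\int f\,P_\mu\p_\alpha\psi\Big|
=\Big|\int_I\!\int\p_\alpha\psi\,\Box w\Big|\les E\|\psi\|_{X_h}.
\]
By duality it suffices to show that $E\les\mu(\ell^{1/2}+\ell\ep K)$. Let $v=P_\mu w$. By \eqref{en0},
\begin{equation}\label{E2}
E^2\les\sup_t\Big|\int_0^t\!\int f\,\p_tv\Big|\le\|\p_tv\|_{L^2L^\infty}.
\end{equation}

The function $\min(\mu^3r,\mu/r)$ has integral $O(\mu\ell)$ over $0<r<1$. Since
$|P_\mu f|\les Q_\mu|f|$, properties (i), (ii) and Young's inequality give
$\|\K P_\mu f\|_{L^2L^\infty}\les\mu\ell$. Apply \eqref{key} to $w$ with $P=P_{\le2\la}$, and note
that $PP_\mu=P_\mu$. We obtain
\[
\|v\|_{L^2L^\infty}\les\|Pw\|_{L^2L^\infty}\les\mu\ell+\ell\ep KE .
\]
To pass to the time derivative we use the equation
\[
\p_t^2v=h^{ij}\p_i\p_jv+P_\mu^2f+[P_\mu,h^{ij}]\p_i\p_jw .
\]
By Bernstein's inequality, Lemma \ref{comm} and \eqref{small},
\[
\|\p_t^2v\|_{L^2L^\infty}\les\mu^2\|v\|_{L^2L^\infty}+\mu^3+\mu^{3/2}E .
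\]
Extend $v$ by zero to $t<0$. At each $x$, Taylor's formula gives
\[
|\p_tv(t)|\le\mu|v(t)|+\mu|v(t-\mu^{-1})|+\int_{t-1/\mu}^t|\p_t^2v|\,dt' .
\]
Therefore
\[
\|\p_tv\|_{L^2L^\infty}\les\mu\|v\|_{L^2L^\infty}+\mu^{-1}\|\p_t^2v\|_{L^2L^\infty}
\les\mu^2\ell+\mu(1+\ell\ep K)E .
\]
Combined with \eqref{E2}, this is the required bound for $E$.

\smallskip
\emph{Step 2: $K$ in terms of the Strichartz constant.} By positivity and density, $K$ can be
computed on nonnegative $G\in C_c^\infty((0,T)\times\R^3)$ with $\|G\|_{L^1L^2}\le1$. For such $G$,
solve $\Box\psi=QG$, $\psi[0]=0$. By \eqref{en1}, $\|\psi\|_{X_h}\les1$.

From $1+|x-y|\le(1+|x|)(1+|y|)$ we see that $(1+|\cdot|)^{-4}\les\varphi*(1+|\cdot|)^{-4}$. Thus
$0\le QG\les\Phi QG$, and hence $0\le\K QG\les\K\Phi\Box\psi$. Now \eqref{key} with $P=\Phi$ gives
\[
\|\K QG\|_{L^2L^\infty}\les\|\Phi\psi\|_{L^2L^\infty}+\ell\ep K .
\]
We have $\Phi=\Phi P_{\le\la}$ and
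$\|P_1\psi\|_{L^\infty}\les\|\psi\|_{L^6}\les\|\nabla\psi\|_{L^2}$. So \eqref{step1} yields
\[
\|\Phi\psi\|_{L^2L^\infty}\les1+\sum_{2\le\mu\le\la}\mu^{-1}\|P_\mu\nabla\psi\|_{L^2L^\infty}
\les\ell(\ell^{1/2}+\ell\ep K).
\]
Taking the supremum over $G$, we find $K\les\ell^{3/2}+\ell^2\ep K$. Since $\ell^2\ep=\ell^{-1}$ is
small and $K$ is finite, $K\les\ell^{3/2}$. Then $\ell\ep K\les1$, and \eqref{step1} with $\mu=\la$
is the assertion of the theorem.
\end{proof}

\section{\bf Control of the null second fundamental form}\label{s5}

Let $\bh=-dt^2+h$, with Levi-Civita connection $\bD$ and curvature $\mathbf R$. Set
\[
a(t)=\ep+\|\p h(t)\|_{L^\infty}+\|\Box h(t)\|_{L^\infty}^{1/2},\qquad
b(t)=\ell\sup_{t<\tau\le T}\frac1{\tau-t}\int_t^\tau a\quad(0\le t<T).
\]
The function $a$ is continuous, so $b$ is bounded and $b\ge\ell a$. By \eqref{small} and the
Hardy--Littlewood maximal theorem,
\begin{equation}\label{ab}
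\|a\|_{L^1}\le\|a\|_{L^2}\le3\ep,\qquad\|b\|_{L^1}\le\|b\|_{L^2}\les\ell\ep .
\end{equation}
The Christoffel symbols $\Gamma$ of $\bh$ are $O(a)$.

\subsection{Structure equations}
We parametrize null geodesics by $t$. They are then defined on all of $I$, with tangent
$L=\p_t+N$, where $N$ is spatial and $h(N,N)=1$. We have $\bD_LL=\kappa L$ with
$\kappa=\Gamma^0_{\alpha\beta}L^\alpha L^\beta$. In particular $\kappa$ and $L(L^\alpha)$ are $O(a)$.

Along such a geodesic let $\Pi_t$ be the plane of spatial vectors orthogonal to $N$, so that
$L^\perp=\Pi_t\oplus\R L$. If $v(t)\in\Pi_t$, then $\bD_Lv\in L^\perp$, and we denote by $v'$ its
component in $\Pi_t$. This defines a metric connection, and in coordinates $v'=\frac{dv}{dt}+O(a|v|)$.
We write endomorphisms of $\Pi_t$ as matrices in an orthonormal frame with $e_1'=e_2'=0$. The
coordinates of $e_1,e_2$ vary by $O(\ep)$ on $I$.

Let $J\in\Pi_t$ be the variation field, at fixed $t$, of a family of null geodesics. Then
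$\bD_L\bD_LJ=\bD_J(\kappa L)+\mathbf R(L,J)L$. Discarding multiples of $L$ gives the Jacobi equation
\begin{equation}\label{jac}
J''=\kappa J'+\mathcal RJ .
\end{equation}
Here $\mathcal Rv$ is the component of $\mathbf R(L,v)L$ in $\Pi_t$, and $\tr\mathcal R=-\Ric(L,L)$.
On a null hypersurface with generator $L$, the null second fundamental form $\chi$ sends $v\in\Pi_t$
to the component of $\bD_vL$ in $\Pi_t$. It is symmetric, and $J'=\chi J$ for variations through
generators. Hence
\begin{equation}\label{ric}
\chi'+\chi^2=\kappa\chi+\mathcal R .
\end{equation}

Let $V_\beta=\bh^{\mu\nu}(\p_\mu\bh_{\nu\beta}-\frac12\p_\beta\bh_{\mu\nu})=O(a)$. The coordinate
formula for the Ricci tensor reads
\[
\Ric_{\alpha\beta}=\tfrac12\Box\bh_{\alpha\beta}+\tfrac12(\p_\alpha V_\beta+\p_\beta V_\alpha)
+O(|\p h|^2).
\]
Thus $\Ric(L,L)=L(V_\beta L^\beta)+O(a^2)$, and the trace of \eqref{ric} becomes
\begin{equation}\label{ray}
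L(\tr\chi+V_\beta L^\beta)=O(|\chi|^2+a^2).
\end{equation}

\subsection{Null hypersurfaces issuing from planes}

\begin{proposition}\label{plane}
Every null geodesic is a generator of a smooth null hypersurface, defined over all of $I$, on which
$|\chi|\les\ell a(t)$.
\end{proposition}

\begin{proof}
Let $t_0$ be a point where $a$ attains its minimum. After a Euclidean motion we may assume that the
geodesic passes through $(t_0,0)$, and that $h(N,\cdot)$ is a positive multiple of $dx^3$ there.
Write $x=(y,z)\in\R^2\times\R$. In this proof $\nabla f$ denotes the gradient in $y$. Consider
\begin{equation}\label{HJ}
\p_tf=H(t,y,f,\nabla f),\qquad f(t_0,\cdot)=0,
\end{equation}
where
\[
H(t,y,z,\xi)=\big(h^{ij}(t,y,z)n_in_j\big)^{1/2},\qquad n=(-\xi,1).
\]
The graph $z=f(t,y)$ of a solution is null, with $h(N,\cdot)=n/H$. Its generator through $(t_0,0)$
is therefore the given geodesic. In the coordinates $(t,y)$ on the graph,
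$L=\p_t-H_\xi\cdot\nabla$.

The method of characteristics gives a smooth solution of \eqref{HJ} with bounded derivatives near
$t_0$. It continues for as long as $\nabla f$ and $\nabla^2f$ stay bounded. We assume that on a compact
interval $I'\ni t_0$
\begin{equation}\label{ba2}
|\nabla f|\le1,\qquad\int_{I'}\|\nabla^2f(t)\|_{L^\infty}^2\,dt\le\ep,
\end{equation}
and we improve these bounds.

\smallskip
\emph{Crude bounds.} For $|\xi|\le1$, a derivative of $H$ in $(y,z,\xi)$ of order $k\le3$ in $(y,z)$
is $O(\la^k)$. If $k=1$ it is also $O(a)$. Differentiating \eqref{HJ} we find $|L\nabla f|\les a$ and
\[
|L\nabla^kf|\les(a+|\nabla^2f|)|\nabla^kf|+
\begin{cases}\la^2,&k=2,\\(\la+|\nabla^2f|)^3,&k=3.\end{cases}
\]
By \eqref{ab}, \eqref{ba2} and Gronwall's inequality along the generators,
\begin{equation}\label{crude}
|\nabla f|\les\ep,\qquad|\nabla^2f|\les\la^2,\qquad|\nabla^3f|\les\la^6 .
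\end{equation}

\smallskip
\emph{The trace.} The vectors $Y_A=\p_A+(\p_Af)\p_3$, $A=1,2$, span $\Pi_t$. Let
$\gamma_{AB}=h(Y_A,Y_B)$. We have
\begin{equation}\label{chif}
h(\chi Y_A,Y_B)=-\bh(L,\bD_{Y_A}Y_B)=-H^{-1}\p_A\p_Bf+O(a).
\end{equation}
In particular $|\chi|\les|\nabla^2f|+a$, and $\chi=O(a(t_0))$ at time $t_0$. Integrating \eqref{ray}
from $t_0$ and using \eqref{ba2}, we get $|\tr\chi|\les a(t)+a(t_0)+\ep\les a(t)$. By \eqref{chif},
\begin{equation}\label{ell}
|\gamma^{AB}\p_A\p_Bf|\les a(t).
\end{equation}

\smallskip
\emph{The full Hessian.} Fix $t$ and $y_0$, and let $\rho=\ep/a(t)\le1$. On the disc $|y-y_0|<\rho$
the matrix $h(t,y,f(t,y))$ varies by $O(a\rho)=O(\ep)$, and $\nabla f=O(\ep)$. Thus $\gamma^{AB}$
varies by $O(\ep)$, and \eqref{ell} gives on this disc
\[
|\gamma^{AB}(t,y_0)\p_A\p_Bf|\les a(t)+\ep\|\nabla^2f(t)\|_{L^\infty}.
\]
Apply Lemma \ref{log} of the Appendix with $2^k=\la^7$. In view of \eqref{crude},
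\[
|\nabla^2f(t,y_0)|\les\ell\big(a(t)+\ep\|\nabla^2f(t)\|_{L^\infty}\big)+\la^{-1}+\rho^{-1}\ep .
\]
The last two terms are $O(a(t))$, and $\ell\ep$ is small. Taking the supremum over $y_0$ gives
\begin{equation}\label{hess}
\|\nabla^2f(t)\|_{L^\infty}\les\ell a(t).
\end{equation}

The integral in \eqref{ba2} is therefore $O(\ell^2\ep^2)=O(\ep/\ell)$. Together with \eqref{crude},
this strictly improves \eqref{ba2} for large $\la$. By continuity, $f$ exists on $I$ and satisfies
\eqref{hess} there. The proposition follows from \eqref{chif}.
\end{proof}

\subsection{Light cones}
Fix $\bp=(\tau,x)$ with $0<\tau\le T$, and put $r=\tau-t$. Let $\mathbb S_\bp\subset\R^3$ be the unit
sphere of $h(\bp)$, with its area element $d\omega$ of total mass $4\pi$. For $\omega\in\mathbb S_\bp$
let $(t,X(t,\omega))$ be the null geodesic with $X(\tau,\omega)=x$ and $\p_tX(\tau,\omega)=\omega$.
These geodesics form the past light cone of $\bp$. Its sections are denoted by $S_t$.

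\begin{proposition}\label{cone}
For $0\le t<\tau$ the map $X(t,\cdot)$ is an embedding, and
\begin{equation}\label{bilip}
|X(t,\omega)-X(t,\tilde\omega)|\gtrsim r|\omega-\tilde\omega| .
\end{equation}
The area element of $S_t$ is $r^2m(t,\omega)\,d\omega$, where $\frac12\le m\le2$. On the cone,
\begin{equation}\label{conest}
\Big|\tr\chi+\frac2r\Big|+|\p_tm|+\frac{|m-1|}{r}\les b(t).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\omega$. A variation field $J=\p_\omega X$ satisfies $L(\bh(J,L))=\kappa\,\bh(J,L)$ and vanishes
at the vertex, so it lies in $\Pi_t$. Let $\J(t)$ be the matrix of the differential
$d_\omega X:T_\omega\mathbb S_\bp=\Pi_\tau\to\Pi_t$. It solves \eqref{jac} with $\J(\tau)=0$ and
$\J'(\tau)=\mathrm{Id}$.

Let $\chi_0$ be the null second fundamental form of the hypersurface that Proposition \ref{plane}
attaches to this geodesic. Set $W=\J'-\chi_0\J$. By \eqref{jac}, and \eqref{ric} for $\chi_0$, the
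curvature cancels:
\[
W'=(\kappa-\chi_0)W,\qquad W(\tau)=\mathrm{Id}.
\]
Put $\theta=\ell\int_t^\tau a$, so that $\theta\le rb(t)$ and $\theta\le3\ell\ep$. Integrating first
this equation and then $\J'=\chi_0\J+W$, we obtain
\[
W=\mathrm{Id}+O(\theta),\qquad\J=-r(\mathrm{Id}+O(\theta)).
\]
Hence $\J$ is invertible and $m=r^{-2}\det\J=1+O(\theta)$. The cone has
\[
\chi=\J'\J^{-1}=\chi_0+W\J^{-1}=-r^{-1}\mathrm{Id}+O(\ell a+\theta/r).
\]
Since $\p_t\log m=\tr\chi+2/r$, this proves \eqref{conest}.

The frame $e_1,e_2$ is constant in coordinates up to $O(\ep)$. So the map
$\omega\mapsto X(t,\omega)+r\omega$ has differential $O(r\ell\ep)$ on $\mathbb S_\bp$. Distances on
$\mathbb S_\bp$ are comparable to Euclidean ones and $\ell\ep$ is small, so \eqref{bilip} follows.
\end{proof}

\section{\bf The Kirchhoff inequality}\label{s6}

We now prove Theorem \ref{kir}, with $b$ as in Section \ref{s5} and
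\[
\K G(\bp)=\frac1{4\pi}\int_0^\tau\!\int_{\mathbb S_\bp}G(t,X(t,\omega))\,r\,m(t,\omega)\,d\omega\,dt .
\]
The bound for $b$ is \eqref{ab}, and (i) is immediate.

\begin{proof}[Proof of {\rm(ii)}]
By \eqref{bilip}, for any $y\in\R^3$ and $\rho>0$ the set $\{\omega:|X(t,\omega)-y|\le\rho\}$ has
measure $\les\min(1,\rho^2/r^2)$. Summing over $\rho=2^j/\mu$, $j\ge0$, we get
\[
r\int_{\mathbb S_\bp}\mu^3(1+\mu|X(t,\omega)-y|)^{-4}\,d\omega\les\min(\mu^3r,\mu/r).
\]
Now integrate against $|f(t,y)|\,dy\,dt$.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
On the cone put $\Lb=\p_t-N$, so that $\bh(L,\Lb)=-2$. In the frame $L,\Lb,e_1,e_2$,
\[
\Box\psi=\bD^2\psi(L,\Lb)-\sum_{A}\bD^2\psi(e_A,e_A)+O(a|\p\psi|).
\]
Since $\bD_L\Lb=2\bD_L\p_t-\kappa L=O(a)$, the first term is $L(\Lb\psi)+O(a|\p\psi|)$. The sum equals
$\Delta_{S_t}\psi-Z\psi$, where $Z=\sum_A(\bD_{e_A}e_A)^\perp$ is the mean curvature vector of $S_t$
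in spacetime. It lies in the span of $L$ and $\Lb$, and
\[
\bh(Z,L)=-\tr\chi,\qquad\bh(Z,\p_t)=-\sum_A\bh(e_A,\bD_{e_A}\p_t)=O(a).
\]
Therefore, by \eqref{conest},
\[
Z=\tfrac12\tr\chi\,(\Lb-L)+O(a)=r^{-1}(L-\Lb)+O(b).
\]
As $Lr=-1$, we arrive at
\[
r\,\Box\psi=L(r\Lb\psi+\psi)-r\Delta_{S_t}\psi+O(rb|\p\psi|).
\]
Multiply by $m$. By \eqref{conest}, the terms $r(Lm)\Lb\psi$ and $(m-1)L\psi$ are $O(rb|\p\psi|)$.
Hence
\begin{equation}\label{ident}
rm\,\Box\psi=L(rm\,\Lb\psi+\psi)-rm\,\Delta_{S_t}\psi+O(rb|\p\psi|).
\end{equation}

We integrate \eqref{ident} with respect to $d\omega\,dt$. The measure $rm\,d\omega$ is the area element
of the closed surface $S_t$ divided by the constant $r$, so the Laplacian contributes nothing. In
the coordinates $(t,\omega)$ the field $L$ is $\p_t$. The function $rm\,\Lb\psi+\psi$ vanishes at
$t=0$ and tends to $\psi(\bp)$ as $t\to\tau$. We conclude that
\[
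\K\Box\psi(\bp)=\psi(\bp)+O\big(\K(b|\p\psi|)(\bp)\big).\qedhere
\]
\end{proof}

This proves Theorem \ref{kir}, and with it Theorems \ref{short}, \ref{str} and \ref{main}.

\section{\bf Appendix: A logarithmic elliptic estimate}

The following lemma is standard. We include its proof for completeness.

\begin{lemma}\label{log}
Let $(\gamma^{AB})$ be a constant symmetric $2\times2$ matrix with eigenvalues in $[C^{-1},C]$. Let $f$
be of class $C^3$ on the disc $U=\{|y|<\rho\}$. For every integer $k\ge1$,
\[
|\nabla^2f(0)|\les_Ck\,\|\gamma^{AB}\p_A\p_Bf\|_{L^\infty(U)}
+2^{-k}\rho\,\|\nabla^3f\|_{L^\infty(U)}+\rho^{-1}\|\nabla f\|_{L^\infty(U)} .
\]
\end{lemma}

\begin{proof}
After a linear change of variables and a dilation, we may assume that $\gamma$ is the identity and
$\rho=1$. Take a radial $\eta\in C_c^\infty(U)$ of integral $1$, and put $\eta_j=4^j\eta(2^j\cdot)$.
The function $\eta_1-\eta_0$ is radial and has mean zero. By Newton's theorem it equals $\Delta\zeta$
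for some $\zeta\in C_c^\infty(U)$. With $\zeta_j=\zeta(2^j\cdot)$ we have
$\eta_{j+1}-\eta_j=\Delta\zeta_j$, and so
\[
\Big|\int(\eta_{j+1}-\eta_j)\nabla^2f\Big|=\Big|\int\nabla^2\zeta_j\,\Delta f\Big|
\le\|\nabla^2\zeta\|_{L^1}\|\Delta f\|_{L^\infty}.
\]
Sum over $0\le j<k$. It remains to note that
\[
\Big|\int\eta_0\nabla^2f\Big|\les\|\nabla f\|_{L^\infty},\qquad
\Big|\nabla^2f(0)-\int\eta_k\nabla^2f\Big|\les2^{-k}\|\nabla^3f\|_{L^\infty}.\qedhere
\]
\end{proof}

\end{document}
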